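\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Asymptotically sharp defect relations for algebroid curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The analogue in Nevanlinna theory of a conjecture of Levin predicts that a Zariski-dense $\delta$-valued holomorphic curve in $\PP^n$ has total defect at most $2\delta+n-1$. The known bounds have order $\delta n$. We prove that the predicted constant is asymptotically correct when either $\delta$ or $n$ tends to infinity with the other fixed, and that it is always correct up to a factor $O(\log 2\delta)$. The results hold for hypersurfaces in general position on any projective variety of dimension $n$.
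\end{abstract}

\maketitle

\section{Introduction}

Nevanlinna's defect relation says that a nonconstant meromorphic function on $\CC$ has total defect at most $2$. We begin by stating its extensions to many-valued functions and to higher dimensions in a common notation.

A \emph{$\delta$-valued curve}, or algebroid curve, in a complex projective variety $X\subset\PP^N$ consists of a connected Riemann surface $M$, a proper holomorphic map $\pi:M\to\CC$ of degree $\delta$, and a nonconstant holomorphic map $f:M\to X$. For hypersurfaces $D_1,\ldots,D_q$ not containing $f(M)$, put
\begin{equation*}
\sigma(f)=\sigma(f;D_1,\ldots,D_q)=\liminf_{r\to\infty}\frac{1}{T_f(r)}\sum_{i=1}^q\frac{m_f(D_i,r)}{\deg D_i}.
\end{equation*}
The proximity function $m_f$ and the characteristic function $T_f$ are recalled in Section~\ref{sback}. The number $\sigma(f)$ is at least the sum of the Nevanlinna defects of the $D_i$. In particular, it is at least the number of $D_i$ that $f$ omits. If $\dim X=n$, we say that the $D_i$ are in \emph{general position on $X$} if $q>n$ and no $n+1$ of them have a common point on $X$.

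The one-dimensional case has been understood since about 1930 (see \cite{Ru2}).

\begin{theorem}[Selberg, Ullrich, Valiron]\label{TSel}
For a $\delta$-valued curve in $\PP^1$ and distinct points $D_1,\ldots,D_q$, we have $\sigma(f)\leq 2\delta$.
\end{theorem}

The single-valued case is due to Cartan for hyperplanes in $\PP^n$, and to Ru \cite{Ru} in general.

\begin{theorem}[Cartan, Ru]\label{TRu}
Let $f:\CC\to X$ have Zariski-dense image, where $\dim X=n$. For hypersurfaces in general position on $X$, we have $\sigma(f)\leq n+1$.
\end{theorem}

Both constants are sharp. For arbitrary $\delta$ and $n$ there is the following result \cite{Stoll} (see also \cite[Th.~4.3]{Ru2}).

\begin{theorem}[Stoll]
For a $\delta$-valued curve in $\PP^n$ and hyperplanes in general position not containing it, we have $\sigma(f)\leq 2\delta n$.
\end{theorem}

Stoll's constant is attained by curves lying in special lines, but it should be far from the truth for nondegenerate curves. In his work on the Subspace Theorem for algebraic points of degree $\delta$, Levin \cite[Conjecture 7.1(a)]{Lev} conjectured that outside a proper closed set the correct constant is $2\delta+n-1$. Under Vojta's dictionary his conjecture predicts the following defect relation.

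\begin{conjecture}\label{conj}
For a $\delta$-valued curve with Zariski-dense image in $\PP^n$ and hyperplanes in general position, we have $\sigma(f)\leq 2\delta+n-1$.
\end{conjecture}

This value is attained (Example~\ref{exlow}). The conjecture thus asserts that the effects of the number of sheets and of the dimension add rather than multiply.

All previous defect relations known to us have order at least $\delta n$. Cartan's Wronskian argument, carried out on $M$, gives $n+1+n(n+1)(\delta-1)$. The other approach passes to the $\delta$th symmetric power, which has dimension $\delta n$. In this way Levin \cite{Lev} obtained $15/2$ for $\delta=n=2$. The recent Nochka--Cartan theorem of Ru and Wang \cite{RW}, applied in the symmetric power, gives $2\delta n-n+1$.

Our first result shows that the coefficient of $\delta$ is $2$ in every dimension.

\begin{theorem}\label{thA}
For every $\epsilon>0$ there is a constant $C(\epsilon)$, depending only on $\epsilon$, with the following property. Let $X$ be a projective variety of dimension $n$, let $D_1,\ldots,D_q$ be hypersurfaces in general position on $X$, and let $f$ be a $\delta$-valued curve with Zariski-dense image in $X$. Then
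\begin{equation*}
\sigma(f)\leq(2+\epsilon)\delta+C(\epsilon)\,n\sqrt{\delta}.
\end{equation*}
\end{theorem}

The second shows that the coefficient of $n$ is $1$ for every number of sheets. For $\delta=1$ it reduces to Theorem~\ref{TRu}.

\begin{theorem}\label{thB}
There is an absolute constant $C$ such that, under the same hypotheses,
\begin{equation*}
\sigma(f)\leq n+1+C\left(\sqrt{n\delta\log\delta}+\delta\log\delta\right).
\end{equation*}
\end{theorem}

No smoothness or transversality is assumed, and the bounds do not depend on $q$ or on the degrees of $X$ and the $D_i$. Let $\Sigma(n,\delta)$ be the supremum of $\sigma(f)$ over all such $X$, $D_i$ and $f$, with $\dim X=n$ and at most $\delta$ sheets. The two theorems and Example~\ref{exlow} give the following.

\begin{corollary}\label{cor}
We have
\begin{equation*}
\Sigma(n,\delta)=(1+o(1))(2\delta+n-1)
\end{equation*}
as $\delta/n^2\to\infty$, and also as $n/(\delta\log 2\delta)\to\infty$. For all $n$ and $\delta$,
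\begin{equation*}
2\delta+n-1\leq\Sigma(n,\delta)\leq C(n+\delta\log 2\delta).
\end{equation*}
The same statements hold if the supremum is restricted to hyperplanes in $\PP^n$.
\end{corollary}

Levin also conjectured that in the plane, if only lines are allowed as exceptional curves, the constant is $3\delta$ \cite[Conjecture 7.5]{Lev}. We obtain the corresponding defect relation, with the exact constant, for all but finitely many $\delta$.

\begin{theorem}\label{thplane}
There is an integer $\delta_0$ with the following property. If $\delta\geq\delta_0$ and $f$ is a $\delta$-valued curve in $\PP^2$ not contained in a line, then $\sigma(f)\leq 3\delta$ for lines in general position. This bound is attained.
\end{theorem}

We do not prove Conjecture~\ref{conj} itself. Also, the results above bound a lower limit. They are not inequalities valid for all $r$ outside a set of finite measure.

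On the arithmetic side, Levin observed that his Conjecture 7.1(a) follows from Vojta's conjecture for points of bounded degree. A proof of the latter over number fields has been announced by OpenAI (see \cite{ZZ} for the reference and the statement of a special case). We know of no way to deduce the analytic statements from it, and we do not use it.

The paper is organized as follows. Section~\ref{sback} fixes notation. In Section~\ref{stwist} we prove a form of Cartan's theorem for $\delta$-valued curves that has no ramification term. It is an analogue of the absolute parametric Subspace Theorem of Evertse and Schlickewei \cite{ES}. We combine it with monomial filtrations, as in \cite{EF,Ru}, and with a probabilistic estimate in the spirit of Wirsing \cite{Wir}. This controls the part of the proximity that comes from a sheet of $f$ being close to several $D_i$ at once.

The remaining part is handled by potential theory, following Eremenko and Sodin \cite{ErS}. They derived the constant $2m$ for a family of functions of which at most $m$ are positive at each point. In Section~\ref{spot} we prove a stable version of their inequality, uniform in $m$ and in the size of the family. This allows us to take $m=\delta$ in place of $m=\delta n$. In Section~\ref{sproof} we apply these results at radii where $T_f$ grows regularly, and prove the upper bounds. The last section contains examples and the questions left open.

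\section{Background Material}\label{sback}

For a function $F$ on $\CC$, let $\langle F\rangle_r$ be its mean on the circle $|z|=r$. Let $f:M\to\PP^N$ be a $\delta$-valued curve. Since $M$ is noncompact, $f$ is given by holomorphic functions with no common zero. Write $\|f\|$ for the maximum of their absolute values. If $D$ is defined by a form $F$, then
\begin{equation*}
T_f(r)=\frac1\delta\Big\langle\sum_{\pi(P)=z}\log\|f(P)\|\Big\rangle_r,\qquad
m_f(D,r)=\frac1\delta\Big\langle\sum_{\pi(P)=z}\log\frac{\|f(P)\|^{\deg F}}{|F(f(P))|}\Big\rangle_r,
\end{equation*}
where fibers are counted with multiplicity. These functions are well defined up to $O(1)$. The function $T_f$ is nondecreasing, unbounded, and convex in $\log r$. The First Main Theorem gives $m_f(D,r)\leq(\deg D)T_f(r)+O(1)$ for $r\geq1$.

Derivatives on $M$ are taken with respect to $z=\pi(P)$. We use the lemma on the logarithmic derivative for algebroid functions \cite{Val,Nog}.

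\begin{lemma}\label{LDL}
Let $g:M\to\PP^N$ be a $\delta$-valued curve, let $h\not\equiv0$ be a quotient of two linear forms in the coordinates of $g$, and let $a\geq1$. Then
\begin{equation*}
\Big\langle\max_{\pi(P)=z}\log^+|h^{(a)}(P)/h(P)|\Big\rangle_r=o(T_g(r))
\end{equation*}
as $r\to\infty$ outside a set of finite Lebesgue measure.
\end{lemma}

The usual statement has $O(\log T_g(r)+\log r)$ on the right. By convexity this is $o(T_g(r))$ unless $T_g(r)=O(\log r)$. In that case $h$ is an algebraic function, and $h^{(a)}/h$ is bounded for large $|z|$.

For $x\in\RR_{\geq0}^q$, let $|x|_1$, $|x|_2$, $|x|_\infty$ be the usual norms, and let
\begin{equation*}
\tail_m(x)=\min_{|I|\leq m}\sum_{i\notin I}x_i
\end{equation*}
be the sum of all but the $m$ largest coordinates. It is nondecreasing in each coordinate, and by Cauchy--Schwarz
\begin{equation}\label{split}
|x|_1\leq\tail_m(x)+\sqrt m\,|x|_2.
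\end{equation}

Now let $X$, $D_i$, $f$ be as in Theorem~\ref{thA}. Raise the forms defining the $D_i$ to powers of a common degree. They then define a finite morphism $X\to\PP^{q-1}$, and composing $f$ with it does not change $\sigma(f)$. \emph{We therefore assume that $X\subset\PP^{q-1}$ and that the $D_i$ are the coordinate hyperplanes $Z_i=0$.} Write $f=(f_1,\ldots,f_q)$ and
\begin{equation*}
\lambda_i(P)=\log\frac{\|f(P)\|}{|f_i(P)|}\geq0.
\end{equation*}
By general position and compactness, all but the $n$ largest of the numbers $\lambda_i(P)$ are bounded independently of $P$. Let $I(P)$ be a set of indices of $n+1$ largest ones, and put $\mathbf c(P)=(\lambda_i(P))_{i\in I(P)}$. Finally, set
\begin{equation*}
u(z)=\sum_{\pi(P)=z}\log\|f(P)\|,\qquad u_i(z)=\sum_{\pi(P)=z}\log|f_i(P)|,\qquad x_i=u-u_i,
\end{equation*}
and $x=(x_1,\ldots,x_q)$. The functions $u$ and $u_i$ are subharmonic on $\CC$. Thus $x_i\geq0$ and $\Delta x_i\leq\Delta u$, while $\langle u\rangle_r=\delta T_f(r)$ and $\langle x_i\rangle_r=\delta m_f(D_i,r)$.

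\section{Cartan's theorem without a ramification term}\label{stwist}

In the next theorem the basis and the weights may vary with $z$, but they must be the same at all points of the fiber over $z$.

\begin{theorem}\label{twist}
Let $g=(g_1,\ldots,g_H):M\to\PP^{H-1}$ be a $\delta$-valued curve not contained in a hyperplane. Let $\mathcal B$ be a finite set of bases $(L_1,\ldots,L_H)$ of the space of linear forms. Let $\Phi(z)$ be the supremum, over these bases and over $\omega\in\RR^H$, of
\begin{equation*}
\frac1H\sum_{b=1}^H\omega_b-\frac1\delta\sum_{\pi(P)=z}\max_b\left(\omega_b+\log\frac{|L_b(g(P))|}{\|g(P)\|}\right).
\end{equation*}
Then $\langle\Phi\rangle_r\leq(1+o(1))T_g(r)$ as $r\to\infty$ outside a set of finite measure.
\end{theorem}

\begin{proof}
Let $\tilde M\to\CC$ be the Galois closure of $\pi$, with group $G$ and field of meromorphic functions $K$. Pulling $g$ back by the $\delta$ maps $\tilde M\to M$ over $\CC$ gives holomorphic vectors $g^1,\ldots,g^\delta$, which $G$ permutes transitively.

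Let $\Pi_a\subset K^H$ be the $K$-span of their derivatives of order less than $a$. Then $\Pi_0=0$. Also $\Pi_H=K^H$, since the Wronskian of $g^1$ is nonzero. For each $a$ choose a set $J_a$ such that the vectors $(g^j)^{(a)}$, $j\in J_a$, give a basis of $\Pi_{a+1}/\Pi_a$. Let
\begin{equation*}
W=\det\big((g^j)^{(a)}\big)_{0\leq a<H,\ j\in J_a}\in K^*,\qquad d_j=\#\{a\mid j\in J_a\}.
\end{equation*}
Note that $\sum d_j=H$. The determinant is unchanged if each column of order $a$ is altered by an element of $\Pi_a$. Moreover, by Leibniz's rule,
\begin{equation}\label{leib}
(\varphi v)^{(a)}\equiv\varphi v^{(a)}\pmod{\Pi_a}\qquad(\varphi\in K,\ v\in\Pi_1).
\end{equation}

We claim that $W$ is holomorphic, even at the ramification points. Fix $z_0\in\CC$. The space $\Pi_1$ is stable under $G$, so it has a basis $v_1,\ldots,v_s$ of meromorphic vectors on $\CC$. Since the local ring at $z_0$ is a discrete valuation ring, we may choose the $v_\nu$ holomorphic and linearly independent at $z_0$. Then $g^j=\sum_\nu\varphi_{j\nu}v_\nu$ with the $\varphi_{j\nu}$ holomorphic above $z_0$. By \eqref{leib}, we may replace the column $(g^j)^{(a)}$ by $\sum_\nu\varphi_{j\nu}v_\nu^{(a)}$, which is holomorphic above $z_0$. This proves the claim. Hence the product $\mathcal N$ of the $G$-translates of $W$ is a nonzero entire function.

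Let $\Lambda(z)\geq1$ be the maximum of $|h^{(a)}(P)/h(P)|$ over $P\in\pi^{-1}(z)$, over $0\leq a<H$, and over the functions $h=L(g)/g_1$ with $L$ in one of the bases. By \eqref{leib} we may also replace each column $(g^j)^{(a)}$ by $g^j_1\cdot(g^j/g^j_1)^{(a)}$.

Fix a basis and $\omega$, and put $A_j=\max_be^{\omega_b}|L_b(g^j)|$. The form $L_b$ takes a value of modulus at most $\Lambda e^{-\omega_b}A_j$ on this column. Expanding the determinant gives
\begin{equation*}
\log|W|\leq H\log\Lambda-\sum_b\omega_b+\sum_jd_j\log A_j+O(1),
\end{equation*}
uniformly in $\omega$. Average this over an unramified fiber of $\tilde M\to\CC$. By transitivity, all the $\log A_j$ have the same average. Dividing by $H$ and taking the supremum over the bases and $\omega$, we obtain
\begin{equation*}
\Phi(z)\leq\frac1\delta\sum_{\pi(P)=z}\log\|g(P)\|+\log\Lambda(z)-\frac{\log|\mathcal N(z)|}{H|G|}+O(1).
\end{equation*}
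The mean $\langle\log|\mathcal N|\rangle_r$ is bounded below for $r\geq1$. The theorem now follows from Lemma~\ref{LDL}.
\end{proof}

Let $\xi$ be uniformly distributed on the simplex $\{\xi\in\RR^{n+1}_{\geq0}\mid|\xi|_1=1\}$. For $\mathbf c\in\RR_{\geq0}^{n+1}$ define
\begin{equation*}
\gamma(\mathbf c)=\min\{\EE(\mathbf c\cdot\xi\mid B):\Pr(B)=1/\delta\}.
\end{equation*}
This function is symmetric, homogeneous, monotone, and superadditive. The minimum is attained by an event $B$ with $\{\mathbf c\cdot\xi<\theta\}\subset B\subset\{\mathbf c\cdot\xi\leq\theta\}$, for some $\theta=\theta(\mathbf c)\in[0,|\mathbf c|_\infty]$. Hence
\begin{equation}\label{quant}
\gamma(\mathbf c)=\theta-\delta\,\EE(\theta-\mathbf c\cdot\xi)^+.
\end{equation}

\begin{theorem}\label{thgamma}
In the setting of Section~\ref{sback}, for every $\epsilon>0$,
\begin{equation*}
\Big\langle\sum_{\pi(P)=z}\gamma(\mathbf c(P))\Big\rangle_r\leq(1+\epsilon)\langle u\rangle_r
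\end{equation*}
for all $r$ outside a set of finite measure.
\end{theorem}

\begin{proof}
Let $V_k$ be the degree $k$ part of the homogeneous coordinate ring $A$ of $X$, and let $H=\dim V_k$. Evaluating a basis of $V_k$ at $f$ gives a curve $g$ as in Theorem~\ref{twist}, with $\log\|g\|=k\log\|f\|+O(1)$.

Let $I\subset\{1,\ldots,q\}$ have $n+1$ elements. By general position, $A$ is a finite module over the polynomial ring $\CC[Z_i\mid i\in I]$. Choose a maximal set of homogeneous elements $e_\nu\in A$ that are linearly independent over this ring. The quotient of $A$ by their span is a torsion module. So the products $e_\nu Z^\alpha$ of degree $k$, with $\alpha\in\mathbb Z_{\geq0}^I$, span a subspace of $V_k$ of codimension $O(H/k)$. Complete them to a basis $\mathcal B_I$ of $V_k$. Put $\alpha(s)=\alpha$ for $s=e_\nu Z^\alpha$, and $\alpha(s)=0$ for the added elements.

As $k\to\infty$, the distribution of $\alpha(s)/k$ over $s\in\mathcal B_I$ tends to that of $\xi$. By equicontinuity and homogeneity, there are numbers $\eta_k\to0$ such that
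\begin{equation}\label{equi}
\frac1H\sum_{s\in\mathcal B_I}\Big(\theta-\frac{\mathbf c\cdot\alpha(s)}{k}\Big)^+\leq\EE(\theta-\mathbf c\cdot\xi)^++\eta_k|\mathbf c|_\infty
\qquad(0\leq\theta\leq|\mathbf c|_\infty).
\end{equation}

Fix $k$. Given $z$ with fiber $P_1,\ldots,P_\delta$, write $I_j=I(P_j)$, $\mathbf c_j=\mathbf c(P_j)$ and $\theta_j=\theta(\mathbf c_j)$. For $\omega\leq0$, let $F_j^\omega$ be the span of the $s\in\mathcal B_{I_j}$ with $\mathbf c_j\cdot\alpha(s)\geq k\theta_j+\omega$, and let $F^\omega=\bigcap_jF_j^\omega$. Choose a basis $L_1,\ldots,L_H$ of $V_k$ and weights $\omega_b\leq0$ such that each $F^\omega$ is spanned by the $L_b$ with $\omega_b\geq\omega$. Only finitely many subspaces occur as $z$ varies, so these bases may be taken from a fixed finite set.

For $s\in\mathcal B_{I_j}$ we have $\log(|s(f(P_j))|/\|f(P_j)\|^k)\leq-\mathbf c_j\cdot\alpha(s)+O(1)$. Since $L_b\in F_j^{\omega_b}$, it follows that
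\begin{equation*}
\omega_b+\log\frac{|L_b(g(P_j))|}{\|g(P_j)\|}\leq-k\theta_j+O(1).
\end{equation*}
On the other hand,
\begin{equation*}
-\sum_b\omega_b=\int_{-\infty}^0\codim F^\omega\,d\omega
\leq\sum_j\int_{-\infty}^0\codim F_j^\omega\,d\omega
=\sum_j\sum_{s\in\mathcal B_{I_j}}(k\theta_j-\mathbf c_j\cdot\alpha(s))^+.
\end{equation*}
Together with \eqref{quant} and \eqref{equi}, these inequalities give
\begin{equation*}
\Phi(z)\geq\frac k\delta\sum_j\gamma(\mathbf c_j)-k\eta_k|x(z)|_1-O(1).
\end{equation*}
Now apply Theorem~\ref{twist}, use $\langle|x|_1\rangle_r\leq q\langle u\rangle_r+O(1)$, and take $k$ large.
\end{proof}

We need two lower bounds for $\gamma$.

\begin{lemma}\label{lprob}
For $\mathbf c\in\RR^{n+1}_{\geq0}$ and every integer $p\geq1$,
\begin{equation*}
|\mathbf c|_1\leq(n+1)\gamma(\mathbf c)+\sqrt{2\log\delta}\,|\mathbf c|_2,\qquad
\tail_p(\mathbf c)\leq2en\,\delta^{1/(p+1)}\gamma(\mathbf c).
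\end{equation*}
\end{lemma}

\begin{proof}
Realize $\xi$ as $Y/|Y|_1$, where $Y$ has independent exponential coordinates of mean $1$. Then $\xi$ is independent of $|Y|_1$, so $\EE(Y\mid\xi)=(n+1)\xi$. For $s>0$, two applications of Jensen's inequality give
\begin{equation*}
e^{-s(n+1)\gamma(\mathbf c)}\leq\delta\,\EE e^{-s(n+1)\mathbf c\cdot\xi}
\leq\delta\,\EE e^{-s\mathbf c\cdot Y}
=\delta\prod_i\frac1{1+sc_i}\leq\delta e^{-s|\mathbf c|_1+s^2|\mathbf c|_2^2/2}.
\end{equation*}
Taking logarithms and optimizing in $s$ proves the first inequality.

For the second, we may assume that $p\leq n$ and $c_1\geq\cdots\geq c_{n+1}$. Let $\mathbf b$ be the indicator vector of $\{1,\ldots,p+1\}$. Divide the indices into consecutive blocks of length $p+1$, discarding an incomplete last block. The properties of $\gamma$ give
\begin{equation*}
\gamma(\mathbf c)\geq\gamma(\mathbf b)\sum_{j\geq1}c_{j(p+1)}\geq\frac{\gamma(\mathbf b)}{p+1}\tail_p(\mathbf c).
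\end{equation*}
If $p<n$, then $\mathbf b\cdot\xi$ is distributed as the $(p+1)$st smallest of $n$ independent uniform points of $[0,1]$. Hence
\begin{equation*}
\Pr(\mathbf b\cdot\xi\leq y)\leq\binom n{p+1}y^{p+1}\leq\Big(\frac{eny}{p+1}\Big)^{p+1}.
\end{equation*}
The resulting bound also holds if $p=n$, since then $\mathbf b\cdot\xi=1$. Therefore
\begin{equation*}
\gamma(\mathbf b)\geq\delta\int_0^{1/\delta}\frac{p+1}{en}\,s^{1/(p+1)}\,ds\geq\frac{p+1}{2en}\,\delta^{-1/(p+1)}.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}\label{cor3}
Let $0<\epsilon_0\leq1/10$ and $p\geq1$. For $r$ outside a set of finite measure,
\begin{align}
\langle|x|_1\rangle_r&\leq(1+\epsilon_0)(n+1)\langle u\rangle_r+\sqrt{2\delta\log\delta}\,\langle|x|_2\rangle_r+O(1),\label{in1}\\
\langle\tail_{p\delta}(x)\rangle_r&\leq6n\,\delta^{1/(p+1)}\langle u\rangle_r+O(1).\label{in2}
\end{align}
\end{corollary}

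\begin{proof}
With sums taken over the fiber above $z$, we have
\begin{equation*}
|x|_1\leq\sum|\mathbf c(P)|_1+O(1),\qquad\tail_{p\delta}(x)\leq\sum\tail_p(\mathbf c(P))+O(1).
\end{equation*}
Since the $\lambda_i$ are nonnegative, $\sum|\mathbf c(P)|_2^2\leq|x|_2^2$, and so $\sum|\mathbf c(P)|_2\leq\sqrt\delta\,|x|_2$. Now combine Lemma~\ref{lprob} with Theorem~\ref{thgamma}.
\end{proof}

\section{A stable form of the Eremenko--Sodin inequality}\label{spot}

This section is independent of the preceding ones. Let $\Omega\subset\CC$ be a bounded open set. For a finite positive measure $\mu$ on $\Omega$, let $\mathcal C(\mu)$ be the set of integrable functions $x\geq0$ on $\Omega$ with $\Delta x\leq\mu$ in the sense of distributions. For such $x$, the distribution $\Delta x$ is a locally finite signed measure. Integrals with no measure indicated are taken with respect to area.

\begin{lemma}\label{L2}
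Let $\chi\in C_c^\infty(\Omega)$ be nonnegative. There is a constant $C=C(\chi,\Omega)$ such that for all $\mu$ and all $x\in\mathcal C(\mu)$,
\begin{equation*}
\int(\chi x)^2\leq C\Big(\mu(\Omega)+\int_\Omega x\Big)\int\chi x.
\end{equation*}
A family of such functions with $\mu(\Omega)+\int_\Omega x$ bounded is relatively compact in $L^1_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
Put $K=\mu(\Omega)+\int_\Omega x$, and choose an open set $\Omega'$ with $\Supp\chi\subset\Omega'\Subset\Omega$. Testing the positive measure $\mu-\Delta x$ against a cutoff function gives $|\Delta x|(\Omega')\leq CK$. On $\Omega'$, the function $x$ is the sum of the logarithmic potential of $\Delta x|_{\Omega'}$ and a harmonic function of $L^1$ norm at most $CK$. Hence $\int_{\Supp\chi}|\nabla x|\leq CK$. The compactness statement follows from Rellich's theorem.

It also follows that $\Delta(\chi x)$ has total variation at most $CK$. Put $a=\int\chi x$. The Fourier transform of $\chi x$ is bounded by $\min(a,CK|\zeta|^{-2})$, and the square of this function has integral $2\pi CKa$. Plancherel's theorem completes the proof.
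\end{proof}

The next lemma is the source of the constant $2$. For finite families it goes back to Eremenko and Sodin \cite{ErS} (see also \cite{EFS}). We need a version for continuous families. We prove it by a blow-up argument, a method used for the related problem of triple points of harmonic measure in \cite{TV}.

\begin{lemma}\label{two}
Let $\rho$ be a finite positive Borel measure on $L^1_{\rm loc}(\Omega)$ concentrated on $\mathcal C(\mu)$. Suppose that
\begin{equation}\label{overlap}
\int\Big(\int_{\{x>0\}}g\Big)\,d\rho(x)\leq\int g
\end{equation}
for every bounded measurable $g\geq0$ with compact support in $\Omega$. Then for every nonnegative $\psi\in C_c^\infty(\Omega)$,
\begin{equation*}
\int\Big(\int x\,\Delta\psi\Big)\,d\rho(x)\leq2\int\psi\,d\mu.
\end{equation*}
\end{lemma}

\begin{proof}
Let $B(z,r)$ denote the open disc with center $z$ and radius $r$. By the differentiation theorem for Radon measures, for each $x\in\mathcal C(\mu)$ and $\mu$-almost every $z$ there is a number $a(x,z)\leq1$ with
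\begin{equation}\label{diff}
|\Delta x-a(x,z)\mu|(B(z,r))=o\big(\mu(B(z,r))\big)\qquad(r\to0).
\end{equation}
These quantities can be computed from countably many radii and test functions, so they are Borel in $(x,z)$. The part of $\Delta x$ singular with respect to $\mu$ is nonpositive. Hence
\begin{equation*}
\int x\,\Delta\psi\leq\int_{\{z\,\mid\,a(x,z)>0\}}\psi\,d\mu.
\end{equation*}
By Fubini's theorem, it suffices to prove that $\rho\{x\mid a(x,z)>0\}\leq2$ for $\mu$-almost every $z$.

For $\mu$-almost every $z$, \eqref{diff} holds for $\rho$-almost every $x$, and there are radii $r_k\to0$ with
\begin{equation*}
0<\mu(B(z,2r_k))\leq8\mu(B(z,r_k)).
\end{equation*}
Indeed, where no such radii exist we have $\mu(B(z,r))=O(r^3)$, and the points with this property form a $\mu$-null set. Fix such a point $z$ and such radii.

Let $B=B(0,2)$. Transport $\mu/\mu(B(z,r_k))$ from $B(z,2r_k)$ to $B$, and call the result $\mu_k$. After passing to a subsequence, the $\mu_k$ converge weakly on $\overline B$ to a measure giving mass at least $1$ to the closed unit disc. Their potentials $\frac1{2\pi}\log|\cdot|*\mu_k$ then converge in $L^1(B)$ to a subharmonic function $v$ that is not harmonic on $B$.

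Let $\mathcal H$ be the set of harmonic functions $h$ on $B$ with $v+h\geq0$ almost everywhere, and put $Z_h=\{v+h=0\}$. No $Z_h$ has full area in $B$. If $h\neq h'$, then $Z_h\cap Z_{h'}\subset\{h=h'\}$ has area zero. Let $Z$ be one of the sets $Z_h$ of positive area if there is one, and a half of $B$ otherwise. Put
\begin{equation*}
g=\frac{\mathbf 1_Z}{|Z|}+\frac{\mathbf 1_{B\setminus Z}}{|B\setminus Z|}.
\end{equation*}
Up to a null set, each set $\{v+h>0\}$ with $h\in\mathcal H$ contains $Z$ or $B\setminus Z$. Thus
\begin{equation}\label{sample}
\int g=2,\qquad\int_{\{v+h>0\}}g\geq1\quad\text{for all }h\in\mathcal H.
\end{equation}
None of these choices depends on $x$.

Now let $x$ satisfy \eqref{diff} with $a=a(x,z)>0$, and put
\begin{equation*}
x_k(\zeta)=\frac{x(z+r_k\zeta)}{a\,\mu(B(z,r_k))}\qquad(\zeta\in B).
\end{equation*}
Then $\Delta x_k-\mu_k\to0$ in total variation on $B$. So $x_k=v+h_k+e_k$, with $h_k$ harmonic and $e_k\to0$ in $L^1(B)$. Since $x_k\geq0$, the subharmonic functions $\max(-h_k,0)$ are bounded in $L^1(B)$. The $h_k$ are therefore locally uniformly bounded below.

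By Harnack's theorem, every subsequence has a further subsequence along which $e_k\to0$ almost everywhere and $h_k$ tends either to $+\infty$ or to some $h\in\mathcal H$. In both cases \eqref{sample} and Fatou's lemma apply, and we conclude that
\begin{equation*}
\liminf_{k\to\infty}\int_{\{\zeta\,\mid\,x(z+r_k\zeta)>0\}}g\geq1.
\end{equation*}
Integrate this over the set of such $x$ with respect to $\rho$. By Fatou's lemma and \eqref{overlap}, applied to the rescaled copies of $g$, we obtain $\rho\{x\mid a(x,z)>0\}\leq\int g=2$.
\end{proof}

We now prove the stable inequality. The essential point is that its constant depends on neither $m$ nor $q$.

\begin{theorem}\label{stable}
Let $\psi\in C_c^\infty(\Omega)$ be nonnegative and let $\epsilon>0$. There is a constant $C=C(\Omega,\psi,\epsilon)$ such that for all positive integers $m$ and $q$, all $\mu$, and all $x=(x_1,\ldots,x_q)$ with $x_i\in\mathcal C(\mu)$,
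\begin{equation*}
\int|x|_1\Delta\psi\leq2m\int\psi\,d\mu+\epsilon\Big(m\mu(\Omega)+\int_\Omega|x|_1\Big)+C\int_\Omega\tail_m(x).
\end{equation*}
\end{theorem}

\begin{proof}
Suppose that for each $k\geq1$ the inequality fails with $C=k$, for some $m_k$, $\mu_k$ and $x^k$. By homogeneity we may assume that $\mu_k(\Omega)+m_k^{-1}\int_\Omega|x^k|_1=1$. Then
\begin{equation}\label{contra}
\frac1{m_k}\sum_i\int x_i^k\,\Delta\psi>2\int\psi\,d\mu_k+\epsilon,\qquad
\frac1{m_k}\int_\Omega\tail_{m_k}(x^k)\leq\frac{\sup|\Delta\psi|}k.
\end{equation}
Fix a small $\eta>0$. Call an index $i$ large if $\int_\Omega x_i^k>1/\eta$, small if $\int_\Omega x_i^k<\eta^4$, and medium otherwise. We bound the contribution of each kind to the left side of the first inequality in \eqref{contra}. The constants $C_1,C_2,\ldots$ below depend only on $\Omega$ and $\psi$.

There are at most $\eta m_k$ large indices, and $\int x_i^k\Delta\psi\leq\int\psi\,d\mu_k\leq\sup\psi$ for every $i$. So the large indices contribute at most $\eta\sup\psi$.

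Let $y$ be the vector formed by the $x_i^k$ with $i$ small. Cover $\Supp\psi$ by at most $C_1\eta^{-2}$ squares $Q$ from a grid of mesh $\eta$, whose open concentric triples $3Q$ lie in $\Omega$. Lemma~\ref{L2}, rescaled to $3Q$, gives for each small $i$
\begin{equation*}
\int_Q(x_i^k)^2\leq C_2\Big(\mu_k(3Q)+\eta^{-2}\int_{3Q}x_i^k\Big)\int_{3Q}x_i^k
\leq C_2\big(\mu_k(3Q)+\eta^2\big)\int_{3Q}x_i^k.
\end{equation*}
Sum over the small indices, and use Cauchy--Schwarz first on each square and then over the squares. This gives
\begin{equation*}
\int_{\Supp\psi}|y|_2\leq C_2^{1/2}\eta\Big(\sum_Q\big(\mu_k(3Q)+\eta^2\big)\Big)^{1/2}\Big(\sum_Q\int_{3Q}|x^k|_1\Big)^{1/2}\leq C_3\eta\sqrt{m_k}.
\end{equation*}
By \eqref{split} and the second inequality in \eqref{contra}, the small indices contribute at most $C_4\eta+o(1)$ as $k\to\infty$.

Let $\rho_k$ be $1/m_k$ times the sum of the point masses at the $x_i^k$ with $i$ medium. These measures have mass at most $\eta^{-4}$. By Lemma~\ref{L2}, they are supported in a fixed compact subset of the metrizable space $L^1_{\rm loc}(\Omega)$. After passing to a subsequence, $\rho_k\to\rho$ weakly and $\mu_k\to\mu$ vaguely. Each element of $\Supp\rho$ is a limit of elements of $\Supp\rho_k$, and so lies in $\mathcal C(\mu)$.

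For $t>0$ we have the pointwise bound
\begin{equation*}
\sum_i\min(x_i^k/t,1)\leq m_k+t^{-1}\tail_{m_k}(x^k).
\end{equation*}
Multiply by $g/m_k$, with $g$ as in Lemma~\ref{two}, and integrate. Letting $k\to\infty$ and then $t\to0$, we see that $\rho$ satisfies \eqref{overlap}. By Lemma~\ref{two}, the medium indices contribute at most $2\int\psi\,d\mu+o(1)$.

It now follows from \eqref{contra} that $\epsilon\leq(\sup\psi+C_4)\eta$. This is false for small $\eta$.
\end{proof}

\section{Proofs of the defect relations}\label{sproof}

We return to the setting of Section~\ref{sback} and write $\sigma=\sigma(f)$. Fix $\epsilon_0$ and $p$ as in Corollary~\ref{cor3}. From now on $C$ denotes an absolute constant, which may change from line to line. Constants implied by $O(\cdot)$ may depend on all the data.

Inside the unit disc, replace $u$ and the $u_i$ by the Poisson integrals of their boundary values. Then subtract $\langle u\rangle_1$ from all of them. They remain subharmonic, and $x_i=u-u_i\geq0$ is unchanged outside the unit disc. For $t\in\RR$ put
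\begin{equation*}
U(t)=\langle u\rangle_{e^t},\quad S(t)=\langle|x|_1\rangle_{e^t},\quad Q(t)=\langle|x|_2\rangle_{e^t},\quad R(t)=\langle\tail_{p\delta}(x)\rangle_{e^t}.
\end{equation*}
The function $U$ is convex, nondecreasing and unbounded, and it vanishes for $t\leq0$. On all of $\RR$ we have $0\leq Q,R\leq S\leq qU+O(1)$. We also have $S\geq\sigma'U-O(1)$ for each $\sigma'<\sigma$. Inequalities \eqref{in1} and \eqref{in2} hold with $r=e^t$ for all $t$ outside a set $E\subset\RR$ of finite measure.

We first choose radii near which $U$ grows regularly. This is a variant of the method of P\'olya peaks. For $k\geq0$ define $t_k$ by $U(t_k)=2^k$, and put $d_k=t_{k+1}-t_k$.

\begin{lemma}\label{peaks}
For each integer $\nu\geq1$ there is an integer $k\geq\nu$ such that $d_{k-j}\leq2d_k$ for $1\leq j\leq\nu$, and $|E\cap[t_{k-\nu},t_{k+1}]|\leq d_k/\nu$.
\end{lemma}

\begin{proof}
The numbers $e_k=\nu|E\cap[t_{k-\nu},t_{k+1}]|$ have a finite sum. If the lemma fails, then $d_k\leq\frac12\max_{1\leq j\leq\nu}d_{k-j}+e_k$ for all $k\geq\nu$. Let $A_l$ and $B_l$ be the maxima of $d_k$ and of $e_k$ over $l\nu\leq k<(l+1)\nu$. For $l\geq1$ we have $A_l\leq\frac12\max(A_{l-1},A_l)+B_l$, and so $A_l\leq\frac12A_{l-1}+2B_l$. Hence $\sum A_l<\infty$. This is impossible, since $t_k\to\infty$.
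\end{proof}

For each $\nu$ choose such a $k$. On the plane with coordinate $\zeta=t+iy$, define
\begin{equation*}
u^\nu(\zeta)=2^{-k}u(e^{t_k+d_k\zeta}),\qquad x^\nu(\zeta)=2^{-k}x(e^{t_k+d_k\zeta}),\qquad\mu^\nu=\Delta u^\nu.
\end{equation*}
Then $x_i^\nu\geq0$ and $\Delta x_i^\nu\leq\mu^\nu$. These objects are periodic in $y$. The mean of $u^\nu$ over a period is $U_\nu(t)=2^{-k}U(t_k+d_kt)$, and we define $S_\nu$, $Q_\nu$, $R_\nu$ in the same way.

We will apply local inequalities to all vertical translates of $(x^\nu,\mu^\nu)$ and average over a period. For compactly supported $C^2$ functions $\alpha$ and $\beta$, the average of $\int\alpha(t)\beta(y)|x^\nu|_1$ is $\int\beta\cdot\int\alpha S_\nu$, and similarly for $Q_\nu$ and $R_\nu$. The average of $\int\alpha(t)\beta(y)\,d\mu^\nu$ is $\int\beta\cdot\int\alpha''U_\nu$.

Lemma~\ref{peaks} gives $U_\nu(-2j)\leq2^{-j}$ for $0\leq j\leq\nu$. Therefore
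\begin{equation}\label{growth}
U_\nu(0)=1,\qquad U_\nu(1)=2,\qquad U_\nu(t)\leq2^{1+t/2}\quad(-2\nu\leq t\leq1).
\end{equation}
Also $S_\nu\leq qU_\nu+O(2^{-\nu})$. Consider the set of $t\in[-2\nu,1]$ with $t_k+d_kt\in E$. Outside a part of measure at most $1/\nu$, we have $U_\nu\leq2^{-\nu}$ on this set. So the integral of $S_\nu$ over it tends to $0$.

Pass to a subsequence along which $U_\nu,S_\nu,Q_\nu,R_\nu$ converge weak-$*$ in $L^\infty$ on every bounded subinterval of $(-\infty,1)$. Call the limits $U_*,S_*,Q_*,R_*$. Almost everywhere, we have $0\leq U_*\leq2^{1+t/2}$, with $U_*\geq1$ on $(0,1)$, and
\begin{gather}
\sigma U_*\leq S_*\leq(1+\epsilon_0)(n+1)U_*+\sqrt{2\delta\log\delta}\,Q_*,\label{lim1}\\
S_*\leq R_*+\sqrt{p\delta}\,Q_*,\qquad R_*\leq6n\,\delta^{1/(p+1)}U_*.\label{lim2}
\end{gather}

Fix a smooth function $\chi:\RR\to[0,1]$, supported in $(-\frac78,\frac78)$ and equal to $1$ on $[0,\frac34]$. Write $\chi_b(t)=\chi(t+b)$. Fix also a smooth function $\kappa:\RR\to[0,1]$ equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. The next lemma says that, at the chosen radii, a large total proximity must be spread over many of the $D_i$ at once.

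\begin{lemma}\label{sqrt}
For every $b\geq0$,
\begin{equation*}
\int\chi_bQ_*\leq C\Big(2^{-b/2}\int\chi_bS_*\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let
\begin{equation*}
\phi(t,y)=\sinh^3\Big(\frac{1-b-t}{15}\Big)\cos^3\Big(\frac y{15}\Big)\qquad\Big(t<1-b,\ |y|<\frac{15\pi}2\Big),
\end{equation*}
and let $\phi=0$ elsewhere. This function is of class $C^2$. Since $(\sinh^3)''\geq9\sinh^3$ and $(\cos^3)''\geq-3\cos^3$ on the relevant ranges, we have $\Delta\phi\geq\phi/40$. On its support, $\phi$ and its derivatives of order at most two are bounded by $Ce^{-(t+b)/5}$. On the square $\Omega=\{|t+b|<\frac78,\ |y|<\frac78\}$ we have $\phi\geq1/C$.

For large $\nu$ put $\phi_\nu=\kappa(t+2\nu)\phi$. This function has compact support. It agrees with $\phi$ for $t\geq1-2\nu$, and $\Delta\phi_\nu\geq0$ outside the rectangle
\begin{equation*}
\Omega_\nu=\{-2\nu\leq t\leq1-2\nu,\ |y|\leq15\pi/2\}.
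\end{equation*}
From $\int x_i^\nu\Delta\phi_\nu\leq\int\phi_\nu\,d\mu^\nu$ we obtain, for every $i$,
\begin{equation*}
\mu^\nu(\Omega)+\int_\Omega x_i^\nu\leq CG,\qquad\text{where}\quad G=\int\phi_\nu\,d\mu^\nu+e^{2\nu/5}\int_{\Omega_\nu}|x^\nu|_1.
\end{equation*}
Apply Lemma~\ref{L2} with $\tilde\chi=\chi_b(t)\chi(y)$, sum over $i$, and use Cauchy--Schwarz. Since $G$ does not depend on $i$, this gives
\begin{equation}\label{loc}
\int\tilde\chi\,|x^\nu|_2\leq C\Big(G\int\tilde\chi\,|x^\nu|_1\Big)^{1/2}.
\end{equation}

The same inequality holds for every vertical translate of $(x^\nu,\mu^\nu)$. By \eqref{growth}, the average of $G$ over these translates is at most
\begin{equation*}
C\int_{-2\nu}^{1-b}e^{-(t+b)/5}\,2^{t/2}\,dt+O(e^{2\nu/5}2^{-\nu})\leq C2^{-b/2}+o(1),
\end{equation*}
because $\frac15<\frac12\log2$. Average \eqref{loc}, use Cauchy--Schwarz again, and let $\nu\to\infty$.
\end{proof}

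\begin{proof}[Proof of Theorem \ref{thB}]
Put $s=\int\chi S_*/\int\chi U_*$. The denominator is at least $3/4$. By \eqref{lim1} and Lemma~\ref{sqrt} with $b=0$,
\begin{equation*}
\sigma\leq s\leq A+B\sqrt s,\qquad A=(1+\epsilon_0)(n+1),\quad B=C\sqrt{\delta\log\delta}.
\end{equation*}
Hence $\sqrt s\leq\sqrt A+B$, and so $\sigma\leq A+B\sqrt A+B^2$. Let $\epsilon_0\to0$.
\end{proof}

Using \eqref{lim2} in place of the upper bound in \eqref{lim1}, the same computation gives
\begin{equation}\label{decay}
\int\chi_bS_*\leq C2^{-b/2}\big(p\delta+n\,\delta^{1/(p+1)}\big)\qquad(b\geq0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thA}]
We may assume that $\sigma\geq2\delta$. Take $p=1$ and put $K=\delta+n\sqrt\delta$. Summing \eqref{decay} over consecutive intervals of length $3/4$ gives
\begin{equation}\label{decay2}
\int_{-\infty}^{3/4-b}(S_*+2\delta U_*)\leq C2^{-b/2}K\qquad(b\geq0).
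\end{equation}
Fix a smooth function $\alpha\geq0$, supported in $(0,\frac12)$, with $\int\alpha=1$. For $b\geq1$ let
\begin{equation*}
\psi(t)=\kappa(t+b+1)\int(s-t)^+\alpha(s)\,ds.
\end{equation*}
This function is smooth, nonnegative, and supported in $[-b-1,\frac12]$. It satisfies $\psi''=\alpha$ for $t\geq-b$, and $|\psi''|\leq Cb$ for $t\leq-b$.

Let $\eta>0$. Apply Theorem~\ref{stable} to the vertical translates of $(x^\nu,\mu^\nu)$, with $m=\delta$, with $\eta$ in place of $\epsilon$, and with the test function $\psi(t)\chi(y)$ on $\Omega=(-b-2,\frac34)\times(-1,1)$. By convexity and \eqref{growth}, the one-sided derivatives of $U_\nu$ lie in $[0,4]$ for $t\leq\frac34$. So the average of $\mu^\nu(\Omega)$ is at most $8$. Averaging and letting $\nu\to\infty$, we find from \eqref{lim2} and \eqref{decay2} that
\begin{equation*}
\int(S_*-2\delta U_*)\psi''\leq C\eta K+C(b,\eta)\,n\sqrt\delta,
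\end{equation*}
where $C(b,\eta)$ depends only on $b$ and $\eta$.

The range $t\geq-b$ contributes at least $(\sigma-2\delta)\int\alpha U_*\geq\sigma-2\delta$ to the left side. By \eqref{decay2}, the range $t\leq-b$ contributes at least $-Cb2^{-b/2}K$. Therefore
\begin{equation*}
\sigma\leq2\delta+C\big(\eta+b2^{-b/2}\big)\big(\delta+n\sqrt\delta\big)+C(b,\eta)\,n\sqrt\delta.
\end{equation*}
It remains to choose $b$ and $\eta$ with $C(\eta+b2^{-b/2})\leq\epsilon$.
\end{proof}

We now turn to the plane. The treatment of degenerate curves is adapted from \cite[Th.~6.1]{Lev}.

\begin{proof}[Proof of Theorem \ref{thplane}]
If $f$ has Zariski-dense image, the bound follows for large $\delta$ from Theorem~\ref{thA} with $\epsilon=1/2$. Otherwise $f$ lifts to the normalization $\Gamma$ of an irreducible plane curve of degree $d\geq2$. Write the pullback of the sum of the lines as $\sum_jw_ja_j$, with distinct points $a_j\in\Gamma$ and $w_1\geq w_2\geq\cdots$.

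Choose a basis $L_0,L_1,L_2$ of linear forms adapted to both filtrations by order of vanishing, at $a_1$ and at $a_2$. At most two of the given lines pass through any point, and their equations are linearly independent. So $w_j\leq\sum_i\ord_{a_j}L_i$ for $j=1,2$. Hence $w_1+w_2\leq3d$.

Let $g$ be the genus of $\Gamma$ and let $k$ be large. Line bundles of degree $2g$ on $\Gamma$ have no base points. So there are sections $s_j$ of the pullback of $\mathcal O(k)$, with pairwise disjoint zero sets, such that $\ord_{a_j}s_j\geq kd-2g$. Apply Theorem~\ref{thgamma} to the image of $\Gamma$ under the $s_j$. Here $n=1$ and $\gamma(\mathbf c)\geq|\mathbf c|_\infty/(2\delta)$. Apply also the First Main Theorem to $s_1$. For any $\epsilon>0$ and sufficiently large $k$, the proximity functions of the points $a_j$ then satisfy
\begin{equation*}
\sum_jm_f(a_j,r)\leq\frac{2\delta+\epsilon}{d}\,T_f(r),\qquad m_f(a_1,r)\leq\frac{1+\epsilon}d\,T_f(r),
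\end{equation*}
outside a set of finite measure. It follows that
\begin{equation*}
\sigma(f)\leq\frac{2\delta w_2+(w_1-w_2)}d\leq\frac{\delta(w_1+w_2)}d\leq3\delta.
\end{equation*}
Example~\ref{exconic} shows that the bound is attained.
\end{proof}

\section{Examples and open questions}

The two examples below are analytic versions of those in \cite[Section 7]{Lev}. The first supplies the lower bound in Corollary~\ref{cor}.

\begin{example}\label{exlow}
Take any $2\delta+n-1$ hyperplanes in general position in $\PP^n$. In suitable coordinates they are $Z_i=0$ for $1\leq i\leq n$, and $Z_0=\ell_j(Z_1,\ldots,Z_n)$ for $1\leq j\leq2\delta-1$. Let $a_i=e^{\alpha_iz}$, with the $\alpha_i$ linearly independent over $\mathbb Q$, and put $b_j=\ell_j(a_1,\ldots,a_n)$. The polynomial
\begin{equation*}
F(z,w)=\prod_{j=1}^\delta(w-b_j)-e^{z^2}\prod_{j=\delta+1}^{2\delta-1}(w-b_j)
\end{equation*}
is monic of degree $\delta$ in $w$. An irreducible factor defines a covering $M\to\CC$ with at most $\delta$ sheets, on which $w$ is holomorphic. Let $f=(w,a_1,\ldots,a_n)$.

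The function $w-b_j$ divides $F(z,b_j)$. Up to a nowhere vanishing factor, $F(z,b_j)$ is a product of nonzero differences $b_j-b_{j'}$, so it has $O(r)$ zeros in $|z|\leq r$. By Jensen's formula, each of the hyperplanes has proximity function $T_f(r)+O(r)$.

The function $e^{z^2}$ is a rational function of $w,a_1,\ldots,a_n$. This implies $r^2=O(T_f(r))$. Since $e^{z^2},a_1,\ldots,a_n$ are algebraically independent, it also implies that $f$ has Zariski-dense image. Thus every one of the hyperplanes has defect $1$, and $\sigma(f)=2\delta+n-1$.
\end{example}

\begin{example}\label{exconic}
Let $b_1,\ldots,b_{2\delta}$ be distinct complex numbers. The algebroid function defined by $\prod_{j\leq\delta}(w-b_j)=e^z\prod_{j>\delta}(w-b_j)$ omits all of them. By Theorem~\ref{TSel} it has exactly $\delta$ values. Let $f=(1,w,w^2)$. Through each point $(1,b_j,b_j^2)$ take the tangent line to the conic and one general line. These $4\delta$ lines are in general position. Each tangent has defect $1$, and each of the other lines has defect at least $1/2$. So $\sigma(f)\geq3\delta$.
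\end{example}

Taking $b=0$ in \eqref{decay} shows that $\Sigma(n,\delta)\leq C(p\delta+n\delta^{1/(p+1)})$ for every $p\geq1$. In particular, $\Sigma(n,\delta)\leq Cp\delta$ when $\delta\geq n^{1+1/p}$. Together with Theorem~\ref{thB}, this determines the order of magnitude of $\Sigma(n,\delta)$ except when $\delta=n^{1+o(1)}$. In that range we do not know whether the logarithm in Corollary~\ref{cor} can be removed.

Theorem~\ref{stable} was proved by compactness, so we have no explicit value for $C(\epsilon)$ or for $\delta_0$. A quantitative form of that theorem would provide both. Conjecture~\ref{conj}, with its exact constant, remains open for $n,\delta\geq2$.

\end{document}
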